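# Horizontal Sato–Tate laws for Kloosterman sums with composite moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katz asked whether the Kloosterman sums $\mathrm{Kl}(a,p)$, with $a$ fixed and $p$ prime, are positive half of the time, whether they have a limiting distribution, and whether they are Hecke eigenvalues. We answer the analogous questions for families of products of $k$ primes, for every $k\ge6$. All $k$ local angles are jointly Sato–Tate distributed, and the sums do not correlate with Hecke eigenvalues. We also show that the signs become equidistributed over $X^{1/u}$-friable squarefree moduli as $u\to\infty$, so each sign occurs on a set of integers of positive lower density. Finally, both signs occur for moduli with exactly three prime factors. The results also hold for Birch's cubic sums. The main tool is a multilinear estimate in the modulus, proved by the trace method on the Farey graph.

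## 1. Introduction

Fix an integer $a\ne0$, and let $f(x)=ax+1/x$ or $f(x)=x^3+ax$. For squarefree $c$ and $(h,c)=1$, put
$$S_c(h)=\frac1{\sqrt c}\sum_{x \bmod c}e\Big(\frac{\bar h f(x)}c\Big),\qquad S(c)=S_c(1),$$
where $x$ is restricted to invertible classes in the first case. Thus $S(c)$ is either the Kloosterman sum $\mathrm{Kl}(a,c)$ or the Birch sum $B(a,c)$. The numbers $S_c(h)$ are real and even in $h$. The Chinese remainder theorem gives
$$S_{mn}(h)=S_m(hn)S_n(hm),\qquad S(c)=\prod_{p\mid c}S_p(c/p). \tag{1}$$
For $p\mid c$ with $p\nmid 6a$, Weil's bound lets us write $S_p(c/p)=2\cos\theta_p(c)$ with $\theta_p(c)\in[0,\pi]$.

Katz [Ka1, Ch. 1] asked three questions about $\mathrm{Kl}(a,p)$ as $p$ varies. Is it positive with density $1/2$? Do its angles equidistribute, presumably for $\mu_{ST}=\frac2\pi\sin^2\theta\,d\theta$? Is it the Hecke eigenvalue of a Maass form? All three are open. Progress has been made on their analogues for composite moduli.

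### Earlier results

*Signs.* Fouvry and Michel [FM] showed that $\mathrm{Kl}(1,c)$ takes each sign for $\gg X/\log X$ squarefree $c\le X$ with at most 23 prime factors. After work of Sivak-Fischler, Matomäki, Xi, Zhang–Zhong and Xiao, the bound was reduced to 4 by Xiao and Li [XL]. A preprint of Liu, as reported in [Q], reaches at most 3. Drappeau and Maynard [DM] reach exactly two prime factors, assuming exceptional zeros. This line of work combines a sieve with the Kuznetsov formula. No substitute for the latter is known for Birch sums; see [Xi1, §1].

*Distribution.* For suitable boxes of almost primes, individual angles equidistribute, and so does the collection of all angles except the one at the largest prime [FM, §6]. The full joint law was not known. In its place one uses inclusion–exclusion or rearrangement inequalities [FM, Ma, Xi1]. The order of magnitude of the absolute moments was found recently [Xi2, JL].

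*Hecke eigenvalues.* Let $\lambda(n)$ denote the Hecke eigenvalues of a primitive Maass cusp form with trivial nebentypus. Xi [Xi1] proved that $\lambda(c)\pm\mathrm{Kl}(1,c)$ takes each sign for $\gg X/\log X$ squarefree $c\le X$ with at most 100 prime factors. He left open whether $\sum\lambda(c)\mathrm{Kl}(1,c)$ exhibits cancellation over boxes of almost primes [Xi1, §§2.2, 6.2]. He also left open the analogue of his theorem for Birch sums, prompted by a question of Katz. Y. Zhang [Zh] proved that exact equality with a multiplicative function fails for almost all products of $k\ge2$ primes.

### Results

Let $U_j$ be the polynomial with $U_j(2\cos\theta)=\sin((j+1)\theta)/\sin\theta$. Fix $K\ge3$ and $0<\gamma<1-2/K$, and put $k=K+3$. For
$$(\log P)^K\le R\le\exp((\log P)^\gamma),$$
let $\mathcal C$ be the set of $k$-tuples of distinct primes with
$$p_1,p_2,p_3\in(P,2P],\qquad p_4,\dots,p_k\in(R,2R].$$
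We write $c=p_1\cdots p_k$.

**Theorem 1.** *As $P\to\infty$, the points $(\theta_{p_1}(c),\dots,\theta_{p_k}(c))$, indexed by $\mathcal C$, equidistribute for $\mu_{ST}^{\otimes k}$.*

*More precisely, let $0<\delta<K(1-\gamma)/2-1$, and let $j_1,\dots,j_k\ge0$ be integers, not all zero. Let each $g_i$ be a complex function with mean square at most $1$ on the primes in the range of $p_i$. Then*
$$\sum_{\mathcal C}\ \prod_{i=1}^k g_i(p_i)\,U_{j_i}\big(S_{p_i}(c/p_i)\big)\ll\frac{|\mathcal C|}{(\log P)^\delta}, \tag{2}$$
*uniformly in $R$ and the $g_i$.*

In particular, $S(c)$ converges in law to a product of $k$ independent semicircular variables, and it is positive for asymptotically half of these moduli. To our knowledge this is the first limit law for $\mathrm{Kl}(a,c)$ with $a$ fixed and $c$ running over squarefree moduli.

An integer is *$y$-friable* if its largest prime factor $P^+$ is at most $y$. Let $\mathcal S(X,u)$ be the set of squarefree $X^{1/u}$-friable integers $c\le X$ coprime to $6a$. For fixed $u$ one has $|\mathcal S(X,u)|\sim \mathfrak c_a\rho(u)X$, where $\rho$ is Dickman's function and $\mathfrak c_a>0$ depends only on $a$. The sum $S(c)$ does not vanish on this set (Lemma 5).

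**Theorem 2.** *For $u$ sufficiently large, $X\ge X_0(a,u)$, and every multiplicative function $g$ with $|g|\le1$,*
$$\sum_{c\in\mathcal S(X,u)}g(c)\operatorname{sgn}S(c)\ll u^{-1/4}\rho(u)X,$$
*with an absolute implied constant. In particular, each sign occurs for a proportion $\frac12+O_a(u^{-1/4})$ of $\mathcal S(X,u)$, and so on a set of integers of positive lower density.*

**Theorem 3.** *In the cubic case, assume that $a$ is odd. For every $k\ge3$, the sum $S(c)$ takes each sign for $\gg_{a,k}X/(\log X)^5$ squarefree $c\le X$ with exactly $k$ prime factors.*

The count here is smaller than in the sieve results, but the number of prime factors is prescribed.

**Corollary 4.** *With $\lambda$ and $\delta$ as above,*
$$\sum_{\mathcal C}\lambda(c)S(c)\ll|\mathcal C|(\log P)^{-\delta}.$$
*For every real $\eta\neq0$, each of the inequalities $\lambda(c)>\eta S(c)$ and $\lambda(c)<\eta S(c)$ holds for a positive proportion of $\mathcal C$. Each also holds on a set of integers of positive lower density.*

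Any $\delta$ is admissible once $K$ is large enough. We do not resolve Katz's questions for prime moduli, nor Xi's Conjectures 2.1 and 2.2, which concern all primes and all integers.

### The method

Suppose that $pmn(m+n)$ is squarefree. By (1),
$$S(pmn)\,S(pm(m+n))\,S(pn(m+n))=(\text{a square})\cdot S_p(mn)\,S_p(m(m+n))\,S_p(n(m+n)).$$
The factors modulo $m$, $n$ and $m+n$ pair off, and what remains is a product of trace functions modulo $p$. The same pairing occurs around every cycle of the Farey graph.

Varying a small factor $q$ of the modulus makes the degree of this graph large, while the graph still splits into small pieces. On most pieces the factor at $p$ behaves like a family of independent random edge weights. This forces cancellation, whatever the factors at $m$ and $n$ are.

The algebraic input follows the "sums of products" method of Katz and of Fouvry, Kowalski and Michel [FKM]. Localising an arithmetic graph and taking high traces is in the spirit of Helfgott and Radziwiłł [HR]. Section 5 adapts the idea of Maier and Tenenbaum [MT], which rests on the inequality $\log 3>1$.

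## 2. Sums modulo one prime

Call $F:\mathbb F_p\to[-1,1]$ *mixing* if $F(0)=0$ and
$$\Big|\sum_{x\in\mathbb F_p^\times}\chi(x)\,e(hx/p)\prod_{i=1}^{l}F(b_ix^\nu)\Big|\le3\sqrt p \tag{3}$$
for all multiplicative characters $\chi$, all $h\in\mathbb F_p$, $\nu\in\{1,2\}$ and $l\ge1$, and all $b_1,\dots,b_l\in\mathbb F_p^\times$ with $b_i\ne\pm b_1$ for $i\ge2$. If $F$ is mixing, so is $x\mapsto F(tx)$ for $t\neq0$.

Put $F_{p,j}(x)=U_j(S_p(x))/(j+1)$ for $x\ne0$, and $F_{p,j}(0)=0$.

**Lemma 5.** (i) *If $p\nmid6a$, then $S_p(x)\ne0$ for all $x\in\mathbb F_p^\times$. The same holds for $p=2$, provided that $a$ is odd in the cubic case.*

(ii) *If $p\ge p_0(a)$ and $j\ge1$, then $F_{p,j}$ is mixing.*

*Proof.* (i) The case $p=2$ is immediate. A sum of $p$-th roots of unity vanishes only if every root occurs equally often. This is impossible for a Kloosterman sum, which has $p-1$ terms. In the cubic case it would force $f$ to permute $\mathbb F_p$. But the conic $x^2+xy+y^2=-a$ has at least $p-1\ge4$ points, and at most two of them have $x=y$.

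(ii) We use the following results of Katz. See [Ka2, Chs. 4, 10, 11] for Kloosterman sums and [Ka3, §§7.9–7.10] for the cubic sums. For $p\ge p_0(a)$ there is a lisse sheaf $\mathcal F$ of rank 2 on $\mathbb G_m/\mathbb F_p$ such that:

- it is pure of weight 0, with trace function $-S_p(x)$;
- its geometric monodromy group is $SL_2$;
- it is tame at $\infty$;
- wild inertia at $0$ acts through the two Artin–Schreier characters attached to $\pm v/x$, where $\pm v\ne0$ are the critical values of $f$ in $\overline{\mathbb F}_p$.

The traces are real and nonzero, so the Frobenius determinants at points of $\mathbb F_p^\times$ equal 1. Hence $\mathrm{Sym}^j\mathcal F$ has trace function $(-1)^jU_j(S_p(x))$.

Let $\mathcal F_b$ be the pullback of $\mathcal F$ by $x\mapsto bx^\nu$. Its geometric monodromy group is still $SL_2$. The ratio of its two wild characters determines $b$ up to sign. So for $b'\ne\pm b$, the sheaf $\mathcal F_{b'}$ is not a rank one twist of $\mathcal F_b$. By the Goursat–Kolchin–Ribet criterion [Ka3, Prop. 1.8.2], a direct sum of sheaves $\mathcal F_b$, with the $b$ distinct up to sign, has geometric monodromy group $\prod SL_2$.

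Since $S_p$ is even, we may assume that any two $b_i$ which agree up to sign are equal. Then $\bigotimes_i\mathrm{Sym}^j\mathcal F_{b_i}$, restricted to the copy of $SL_2$ belonging to $b_1$, is a multiple of $\mathrm{Sym}^j$. It therefore has no geometric constituent of rank one.

Twist this tensor product by the rank one sheaf with trace function $\chi(x)e(hx/p)$. The result has $H^0_c=H^2_c=0$. Its rank is $(j+1)^l$, and its slopes are at most 2 at $0$ and at most 1 at $\infty$. The Euler–Poincaré formula gives $\dim H_c^1\le3(j+1)^l$, and Deligne's theorem [De] gives (3). ∎

## 3. An inequality on the Farey graph

This section does not involve $S$, and $a,b$ denote numerators of fractions. All implied constants in it are absolute.

**Theorem 6.** *Let $F$ be a mixing function modulo a prime $p$. Let $D,d,s$ be positive integers with $p\nmid s$, and let $\mathcal Q$ be a set of at most $d$ positive divisors of $D$. Suppose that*
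$$H\ge\max(D,3),\qquad \log(2d)\log H\le\tfrac1{300}\log p,\qquad N\ge sp^{4/5}. \tag{4}$$
*For $N<m\le2N$, let $A_m,B_m$ be arbitrary complex functions on $(\mathbb Z/m\mathbb Z)^\times$. For $q\in\mathcal Q$, let $W_q$ be a function on $(\mathbb Z/s\mathbb Z)^2$ with $|W_q|\le1$. Then*
$$\sum_{q\in\mathcal Q}\ \sum_{\substack{N<m,n\le2N\\(m,n)=(mn,D)=1}}A_m(qn)\,B_n(qm)\,W_q(m,n)\,F(qmn)$$
$$\ll\big(\sqrt d+\sqrt{\log H}\big)\|A\|_2\|B\|_2+\frac{dN^2}{H}\|A\|_\infty\|B\|_\infty,$$
*where $\|A\|_2^2=\sum_m\sum_x|A_m(x)|^2$ and $\|A\|_\infty=\max_{m,x}|A_m(x)|$.*

For bounded $A$ and $B$, the trivial bound is $O(dN^2)$. We first need to count certain walks.

**Lemma 7.** *In a simple graph with $n$ vertices and maximum degree at most $d$, the number of closed walks of length $2L$ that use no edge exactly once is at most $n^2\big(C_0(\sqrt d+\sqrt L)\big)^{2L}$. Here $C_0$ is an absolute constant.*

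*Proof.* Give the edges independent weights, equal to $2$ with probability $1/3$ and to $-1$ otherwise. These weights have mean zero, and all their higher moments are at least 1. Let $M$ be the weighted adjacency matrix and $M'$ an independent copy. The number of walks in question is at most
$$\mathbb E\operatorname{tr}M^{2L}\le n\,\mathbb E\|M\|^{2L}\le n\,\mathbb E\|M-M'\|^{2L}.$$

Bandeira and van Handel [BH, Cor. 3.12] prove the following. Let $Y$ be a symmetric $n\times n$ matrix with independent, symmetrically distributed entries bounded by $\sigma_*$, and suppose that the variances in each row sum to at most $\sigma^2$. Then
$$\mathbb P(\|Y\|\ge3\sigma+t)\le n\exp(-t^2/C\sigma_*^2)\qquad(t\ge0),$$
with $C$ absolute. Apply this to $Y=M-M'$ with $\sigma=2\sqrt d$ and $\sigma_*=3$, and integrate. ∎

*Proof of Theorem 6.* Put $L=\lceil\log H\rceil$. By (4),
$$L\le H\le p^{1/150},\qquad d^{2L}\le p^{1/75}. \tag{5}$$

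**Step 1: Farey fractions.** Let $\mathcal V$ be the set of reduced fractions $a/m\in\mathbb Q$ with $N<m\le2N$ and $(m,D)=1$. For $a/m,\,b/n\in\mathcal V$, put
$$T(a/m,b/n)=W_q(m,n)F(qmn)\quad\text{if } an-bm=D/q\text{ with } q\in\mathcal Q,$$
and put $T=0$ otherwise.

Each triple $(q,m,n)$ in the theorem gives exactly one solution of $an-bm=D/q$ with $0\le a<m$, and both fractions are then reduced. Conversely, this equation and $(mn,D)=1$ force $(m,n)=1$. Moreover $qn\equiv D\bar a\pmod m$ and $qm\equiv-D\bar b\pmod n$. So the sum to be estimated equals
$$\sum_{x\in\mathcal V\cap[0,1)}\ \sum_{y\in\mathcal V}\alpha(x)T(x,y)\beta(y),\qquad \alpha(a/m)=A_m(D\bar a),\quad\beta(b/n)=B_n(-D\bar b). \tag{6}$$
The functions $\alpha,\beta$ have period 1. Their $\ell^2$ norms over a period are at most $\|A\|_2$ and $\|B\|_2$.

Cut $[0,1)$ into $\lfloor N^2/D\rfloor$ equal intervals $I$. Their length lies between $D/N^2$ and $2D/N^2$. Let $I^+$ be the interval with the same centre as $I$ and three times the length. If $x\in I$ and $T(x,y)\ne0$, then $|x-y|<D/N^2$, so $y\in I^+$. Let $T_I$ be the restriction of $T$ to $I\times I^+$.

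**Step 2: local coordinates.** Let $\mathcal B$ be the set of primitive vectors in $\mathbb Z^2\cap[-18D,18D]^2$. For $\xi\in\mathbb Z^2$, put
$$\mathcal B_\xi=\{v\in\mathcal B:N<\xi\cdot v\le2N\}.$$
Form a bipartite graph on two copies of $\mathcal B_\xi$. Join $v$ on the left to $w$ on the right when $\det(v,w)=D/q$ for some $q\in\mathcal Q$. Give this edge $e$ the weight
$$T_\xi(v,w)=W_q(\xi\cdot v,\xi\cdot w)\,F(Q_e(\xi)),\qquad Q_e(\xi)=q\,(\xi\cdot v)(\xi\cdot w).$$
The graph has two properties that we need.

(a) *All degrees are at most $d$.* Given $v$ and $q$, the solutions $w$ form a coset of $\mathbb Zv$. So $\xi\cdot w$ runs through a progression of difference $\xi\cdot v>N$, which meets $(N,2N]$ at most once. The same argument applies to right vertices, and to the rows of $T$.

(b) *Distinct edges give quadratic forms $Q_e$ that are not proportional modulo $p$.* Two distinct vectors of $\mathcal B_\xi$ are primitive and not opposite. Their determinant is therefore nonzero, and its size is at most $2(18D)^2<p$. Also $q<p$. So $Q_e$ modulo $p$, up to a scalar, determines the pair $\{v,w\}$. The sign of the determinant then determines the edge.

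Suppose that $I$ contains a fraction $a_0/m_0\in\mathcal V$, and fix one. Choose $b_0,n_0$ with $a_0n_0-b_0m_0=1$ and $0<n_0\le m_0$. Put $\xi(I)=(m_0,n_0)\in(0,2N]^2$. This vector determines $a_0/m_0$, so the map $I\mapsto\xi(I)$ is injective.

For $a/m\in\mathcal V\cap I^+$, write $(m,a)=v_1(m_0,a_0)+v_2(n_0,b_0)$. Then $v$ is primitive, $m=\xi(I)\cdot v$, and
$$|v_2|=|a_0m-am_0|\le16D,\qquad|v_1|=|m-v_2n_0|/m_0\le18D.$$
If $b/n$ corresponds to $w$ in the same way, then $an-bm=\det(v,w)$. Hence $T_I$ is a submatrix of $T_{\xi(I)}$.

**Step 3: most local matrices have small norm.** We claim that
$$\|T_\xi\|\le e^3C_0(\sqrt d+\sqrt L) \tag{7}$$
for all but $O(N^2/H^2)$ integer points $\xi\in(0,2N]^2$.

Put $G=\lceil H^4\rceil$, and cut $(0,2N]^2$ into $G^2$ squares of side $Y=2N/G$. Note that $Y/s\ge p^{4/5}H^{-4}\ge1$. Discard every square that meets one of the $O(H^2)$ lines $\xi\cdot v=N$ or $\xi\cdot v=2N$ with $v\in\mathcal B$. Each line meets $O(G)$ squares, so this removes $O(H^2GY^2)=O(N^2/H^2)$ points.

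Split each remaining square into residue classes modulo $s$, and call the resulting sets *cells*. On a cell $\Omega$, the graph and all the factors $W_q$ are constant. The graph has $O(H^2)$ vertices, and $|\Omega|\ll(Y/s)^2$.

We have $\|T_\xi\|^{2L}\le\operatorname{tr}(T_\xi T_\xi^*)^L$. Expand the trace as a sum over closed walks of length $2L$, and sum over $\xi\in\Omega$. By Lemma 7, the walks that use no edge exactly once contribute
$$\ll(Y/s)^2H^4\big(C_0(\sqrt d+\sqrt L)\big)^{2L}. \tag{8}$$

Consider any other walk. List its edges, with multiplicity, as $e_1,\dots,e_{2L}$, where $e_1$ occurs only once. Up to a constant of modulus at most 1, its weight is
$$\Phi(\xi)=\prod_iF(Q_{e_i}(\xi)).$$
To bound the Fourier transform of $\Phi$ on $\mathbb F_p^2$, split $\mathbb F_p^2\setminus\{0\}$ into the $p+1$ lines $\{x\xi_0:x\in\mathbb F_p^\times\}$. If some $Q_{e_i}(\xi_0)$ is zero, then $\Phi$ vanishes on the line. By (b), at most $8L$ lines satisfy $Q_{e_i}(\xi_0)=\pm Q_{e_1}(\xi_0)$ for some $i\ge2$. On every other line, (3) applies with $\nu=2$ and $b_i=Q_{e_i}(\xi_0)$. Thus, for all $h\in\mathbb F_p^2$,
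$$\sum_{\xi\in\mathbb F_p^2}\Phi(\xi)e(h\cdot\xi/p)\ll Lp^{3/2}.$$

The cell is a product of two progressions, each with difference $s$ coprime to $p$ and length $O(Y/s)$. Completing the sum gives
$$\sum_{\xi\in\Omega}\Phi(\xi)\ll Lp^{-1/2}(Y/s+p\log p)^2\ll(Y/s)^2LH^8p^{-1/10}(\log p)^2.$$
There are $O(H^2d^{2L})$ walks. By (5), these walks contribute in total
$$\ll(Y/s)^2p^{13/150-1/10}(\log p)^2\ll(Y/s)^2.$$

So (8) bounds $\sum_{\xi\in\Omega}\|T_\xi\|^{2L}$. By Markov's inequality, (7) fails for $O((Y/s)^2H^4e^{-6L})=O((Y/s)^2H^{-2})$ points of $\Omega$. There are at most $G^2s^2$ cells, and the claim follows.

**Step 4: conclusion.** By Cauchy–Schwarz, the intervals $I$ for which $\xi(I)$ satisfies (7) contribute $O((\sqrt d+\sqrt L)\|A\|_2\|B\|_2)$ to (6). Only $O(N^2/H^2)$ other intervals meet $\mathcal V$. Each contains $O(D)$ fractions, since distinct fractions are at least $1/(4N^2)$ apart. Each row of $T$ has at most $d$ nonzero entries. So these intervals contribute $O(dN^2H^{-1}\|A\|_\infty\|B\|_\infty)$. ∎

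## 4. Proof of Theorem 1

By Weyl's criterion it suffices to prove (2). Put $\Lambda=\log P$. Let $\pi_P$ and $\pi_R$ count the primes in $(P,2P]$ and $(R,2R]$, so that $|\mathcal C|\sim\pi_P^3\pi_R^K$. By the mean square hypothesis, the terms with $|g_i(p_i)|>\Lambda^K$ for some $i\le3$ contribute $O(|\mathcal C|\Lambda^{-K})$. We may therefore assume that $|g_i|\le\Lambda^K$ for $i\le3$.

**Case 1: one of $j_1,j_2,j_3$ is nonzero.** By symmetry, let $j_3\neq0$. Fix $p=p_3$. For a small $\varepsilon>0$, put
$$J=\lfloor\Lambda^{1-\gamma-2\varepsilon}\rfloor,\qquad H=\exp(\Lambda^{1-\varepsilon}).$$

For each $i\ge4$, list the primes of $(R,2R]$ in decreasing order of $|g_i|$. Cut the list into blocks of $J$ primes, the last block possibly shorter. Let $M_i(\mathfrak B)$ be the maximum of $|g_i|$ on a block $\mathfrak B$. Each maximum after the first is at most the mean of $|g_i|$ over the preceding block. Since $\pi_R\ge J^2$,
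$$\sum_{\mathfrak B}M_i(\mathfrak B)\le\pi_R^{1/2}+\pi_R/J\ll\pi_R/J. \tag{9}$$

Fix blocks $\mathfrak B_4,\dots,\mathfrak B_k$. Let $D=s$ be the product of the primes in their union. Let $\mathcal Q$ be the set of products $q=p_4\cdots p_k$ of distinct primes $p_i\in\mathfrak B_i$, and put $d=J^K$. For primes $m,n\ne p$, set
$$A_m(x)=g_1(m)U_{j_1}(S_m(px)),\qquad B_n(x)=g_2(n)U_{j_2}(S_n(px)).$$
Set $A_m=0$ and $B_n=0$ for all other $m,n$. Then $\|A\|_2^2,\|B\|_2^2\ll P\pi_P$.

Consider the factors of (2) with $i\ge4$, summed over the at most $K!$ tuples with product $q$. They form a function of $(m,n)=(p_1,p_2)$ modulo $D$, of size $O(\prod_iM_i(\mathfrak B_i))$. After normalisation we take this function as $W_q$. The factor with $i=3$ is $g_3(p)(j_3+1)F_{p,j_3}(qmn)$.

We have $\log D\ll\Lambda^{1-2\varepsilon}$, so (4) holds with $N=P$ when $P$ is large. Also $d\ge\log H$ when $\varepsilon$ is small. By Theorem 6, the contribution of $p$ and these blocks is
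$$\ll|g_3(p)|\,J^{K/2}P\pi_P\prod_{i\ge4}M_i(\mathfrak B_i).$$
Summing over $p$ and over the blocks with (9) gives $O(|\mathcal C|\Lambda J^{-K/2})$. This proves (2) when $\varepsilon$ is small enough.

**Case 2: $j_1=j_2=j_3=0$.** Fix $p_3,\dots,p_k$ and put $q=p_4\cdots p_k$. The product of the $U_{j_i}$ in (2) equals $\Psi(p_1p_2)$ for a bounded function $\Psi$ on $(\mathbb Z/q\mathbb Z)^\times$. Some $j_i$ with $i\ge4$ is nonzero. So Lemma 5 and the Chinese remainder theorem give
$$\sum_x\Psi(x)\chi(x)\ll qR^{-1/2}$$
for every character $\chi$ modulo $q$. The moduli of these sums are the singular values of the matrix $(\Psi(xy))_{x,y}$.

Each class modulo $q$ contains $O(P/q)$ integers of $(P,2P]$. Hence the sum over $p_1,p_2$ is $O(R^{-1/2}P\pi_P)$. Excluding coincidences among $p_1,p_2,p_3$ changes it by only $O(\pi_P\Lambda^{2K})$. The total is $O(|\mathcal C|\Lambda^{1-K/2})$, which suffices. ∎

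## 5. Balanced factorisations of friable integers

Theorem 6 needs two factors of the modulus of nearly the same size. We construct a weight that counts such factorisations and is nearly constant on friable integers.

In this section and the next, $u$ is large and $X$ is sufficiently large in terms of $u$. In this section $\ell$ denotes a prime, implied constants are absolute, and $\kappa$ denotes a positive absolute constant that may change from line to line. Put
$$y=X^{1/u},\qquad z=y^{1/u},\qquad\sigma=1-\frac{\beta}{\log y},\qquad Z=\prod_{\ell\le y}(1+\ell^{-\sigma}),$$
where $\beta>0$ solves $e^\beta=1+u\beta$. Then $u\le e^\beta\le u^2$.

We use the classical estimate [Te, Ch. III.5]
$$\rho(u)\asymp u^{-1/2}\exp\Big(-u\beta+\int_0^1\frac{e^{\beta x}-1}{x}\,dx\Big).$$
By the prime number theorem, $\log Z$ equals $\log\log y$ plus the same integral, up to $O(1)$. Hence
$$X^\sigma Z/\log y\ll\sqrt u\,\rho(u)X. \tag{10}$$

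Fix a smooth even function $w\ge0$ supported in $[-\frac1{10},\frac1{10}]$, with $\int w=1$. For squarefree $y$-friable $b$, let $b_0$ be the product of the primes $\ell\le z$ dividing $b$. Put $h(b)=3^{-\omega(b_0)}2^{-\omega(b/b_0)}$, where $\omega$ counts prime factors. Define
$$\mathcal W(b)=\mathbf 1_{P^+(b)>\sqrt y}\;h(b)\sum_{\substack{tmn=b\\ t\mid b_0,\ t\le y}}w\Big(\log\frac mn\Big).$$

**Lemma 8.** *There are a number $\Theta\asymp\sqrt u\log y$ and an absolute constant $C$ such that the function*
$$\Delta(b)=\max\big(|\Theta\mathcal W(b)-1|-Cu^{-1/4},\,0\big)$$
*satisfies $\sum_b\Delta(b)b^{-\sigma}\ll u^{-10}Z$. The sum is over squarefree $y$-friable $b$.*

*Proof.* Choose $b$ at random with probability $b^{-\sigma}/Z$. We must show that $\mathbb E\Delta\ll u^{-10}$.

The events $\ell\mid b$ are independent, with probabilities $\pi_\ell=1/(1+\ell^\sigma)$. We have $\sum_{\ell\le z}|\pi_\ell-1/\ell|\ll1$. Call $\ell$ a *top prime* if $\sqrt y<\ell\le y$. For top primes,
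$$\sqrt u/(2\ell)\le\pi_\ell\le\ell^{-\sigma}\le u^2/\ell.$$
Let $\mathcal T$ be the event that $b$ has a top prime factor. Its complement has probability at most $e^{-\kappa\sqrt u}$, and $\Delta\le1$ there. For every function $\Gamma\ge0$,
$$\mathbb E[\Gamma(b)\mathbf 1_{\mathcal T}]\le u^2\,\mathbb E\sum_{\ell\text{ top},\ \ell\nmid b}\frac{\Gamma(\ell b)}\ell. \tag{11}$$

Given $b$, choose independent $\epsilon_\ell$ for $\ell\mid b$. Take $\epsilon_\ell$ uniform on $\{0,\pm1\}$ if $\ell\le z$, and uniform on $\{\pm1\}$ otherwise. Put $Y_b=\sum\epsilon_\ell\log\ell$. Then $\mathcal W(b)\le\mathbb E_\epsilon w(Y_b)$, with equality when $\mathcal T$ holds and $b_0\le y$. The characteristic function of $Y_b$ is
$$\phi_b(\tau)=\prod_{\ell\mid b_0}\frac{1+2\cos(\tau\log\ell)}3\prod_{\ell\mid b/b_0}\cos(\tau\log\ell).$$

**The typical event.** For integers $0\le j\le\log\log z$, put $z_j=z^{e^{-j}}$. Let $\omega_j$ count the prime factors of $b$ in $(z_j,z]$. Its mean is $j+O(1)$. Let $\mathcal G$ be the event that $b_0\le y$ and
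$$\omega_j\ge0.95j-u^{1/4}\quad\text{for all these } j.$$
This event depends only on $b_0$. We have
$$\mathbb E\,b_0^{1/\log z}\ll1,\qquad \mathbb E\,e^{(0.95j-\omega_j)/20}\ll e^{-j/1000}.$$
By Markov's inequality, $\mathcal G$ fails with probability $O(\exp(-u^{1/4}/20))$.

Chebyshev's bound gives $\sum_{\ell\text{ top}}w(x\pm\log\ell)/\ell\ll1/\log y$, uniformly in $x$. So (11) yields
$$\mathbb E[\Delta\mathbf 1_{\mathcal T\setminus\mathcal G}]\le\mathbb E[(1+\Theta\mathcal W)\mathbf 1_{\mathcal T\setminus\mathcal G}]\ll u^{5/2}\exp(-u^{1/4}/20).$$

It remains to treat $\mathcal T\cap\mathcal G$. On this event
$$\mathcal W(b)=\frac1{2\pi}\int\hat w(\tau)\phi_b(\tau)\,d\tau=\mathcal W_1(b)+\mathcal W_2(b),$$
where $\mathcal W_1$ is the part of the integral with $|\tau|\le1/\log y$.

**Small frequencies.** Let $V(b)$ be the variance of $Y_b$, and put $V_0=\mathbb EV(b)$. Then
$$V_0\asymp(\log y)^2\int_0^1xe^{\beta x}dx\asymp u(\log y)^2.$$
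Define $\Theta=\sqrt{2\pi V_0}$. The quantity $V(b)/(\log y)^2$ is a sum of independent variables in $[0,1]$. By Chernoff's bound, $|V(b)/V_0-1|\le u^{-1/4}$ outside an event of probability $O(e^{-\kappa\sqrt u})$. On that exceptional event we use the trivial bound $\Theta\mathcal W_1\ll\sqrt u$.

Outside it, write $V=V(b)$. For $|\tau|\le1/\log y$, Taylor expansion of each factor gives
$$\phi_b(\tau)=e^{-V\tau^2/2}+O\big(\tau^4V(\log y)^2e^{-\kappa V\tau^2}\big).$$
Since $\hat w(\tau)=1+O(\tau^2)$, we obtain $\mathcal W_1=(2\pi V)^{-1/2}(1+O(1/u))$. Thus $|\Theta\mathcal W_1-1|\le Cu^{-1/4}$ for a suitable $C$.

By Cauchy–Schwarz, the lemma will follow from
$$\mathbb E[\mathcal W_2^2\mathbf 1_{\mathcal T\cap\mathcal G}]\ll e^{-\kappa\sqrt u}/(\log y)^2. \tag{12}$$

**Large frequencies.** If $\ell\nmid b$ is a top prime, then $\mathcal W_2(\ell b)=\psi_b(\log\ell)$, where
$$\psi_b(x)=\frac1{2\pi}\int_{|\tau|>1/\log y}\hat w(\tau)\phi_b(\tau)e^{i\tau x}d\tau.$$
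By Chebyshev's bound and the Sobolev inequality on unit intervals,
$$\sum_{\ell\text{ top}}\frac{|\psi_b(\log\ell)|^2}{\ell}\ll\frac1{\log y}\int_{\mathbb R}\big(|\psi_b|^2+|\psi_b'|^2\big).$$
By (11) and Plancherel's theorem, (12) therefore follows from
$$\int_{|\tau|>1/\log y}(1+\tau^2)\,|\hat w(\tau)|^2\,\mathbb E[\phi_b(\tau)^2\mathbf 1_{\mathcal G}]\,d\tau\ll\frac{e^{-\kappa\sqrt u}}{\log y}. \tag{13}$$

The range $|\tau|>\log y$ is negligible, because $\hat w$ decays rapidly. In the remaining range, the prime number theorem gives
$$\sum_{\ell\text{ top}}\frac{\sin^2(\tau\log\ell)}\ell=\int_{1/2}^1\sin^2(x\tau\log y)\frac{dx}x+o(1)\gg1.$$
Hence
$$\mathbb E\,\phi_{b/b_0}(\tau)^2\le\prod_{\ell\text{ top}}\big(1-\pi_\ell\sin^2(\tau\log\ell)\big)\le e^{-\kappa\sqrt u}.$$

Now put $\tau_0=\min(|\tau|,1)$. If $\tau_0\log z\ge1$, take $j=\lfloor\log(\tau_0\log z)\rfloor$, so that $\log z_j\ge1/\tau_0$. Using $\mathbf 1_{\mathcal G}\le3^{\omega_j-0.95j+u^{1/4}}$, we get
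$$\mathbb E[\phi_{b_0}(\tau)^2\mathbf 1_{\mathcal G}]\le3^{u^{1/4}-0.95j}\prod_{z_j<\ell\le z}\Big(1+\pi_\ell\,\frac{4\cos(\tau\log\ell)+2\cos(2\tau\log\ell)}3\Big).$$
We have
$$\sum_{z_j<\ell\le z}\frac{\cos(\tau\log\ell)}{\ell}\le\log(2+|\tau|)+O(1),$$
and the same bound holds with $2\tau$ in place of $\tau$. To see this, bound the primes up to $e^{2+|\tau|}$ trivially. The others contribute $O(1)$, by partial summation from the prime number theorem, because $|\tau|\log z_j\ge1$. So the product above is $O((2+|\tau|)^2)$.

The variables $b_0$ and $b/b_0$ are independent, and $0.95\log3>1.04$. Therefore
$$\mathbb E[\phi_b(\tau)^2\mathbf 1_{\mathcal G}]\ll e^{-\kappa\sqrt u}(2+|\tau|)^2\min\big(1,(\tau_0\log z)^{-1.04}\big).$$
So the integral in (13) is $O(e^{-\kappa\sqrt u}/\log z)$. Since $\log z=(\log y)/u$, this proves (13). ∎

## 6. Proof of Theorem 2

We may assume that $g$ vanishes except on squarefree integers coprime to $6a$. Terms on which $g$ vanishes are omitted below. Put $\Lambda=\log X$ and $K=16$.

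**Step 1: extracting primes.** Let $\mathcal I$ be the set of primes in $(\exp\Lambda^{1/4},\exp\Lambda^{1/3}]$, and put $E=\sum_{r\in\mathcal I}1/r\asymp\log\Lambda$. Write $\sum'_q$ for $E^{-K}$ times the sum over ordered $K$-tuples of distinct primes $r_1,\dots,r_K\in\mathcal I$, with $q=r_1\cdots r_K$.

Here $q=X^{o(1)}$ and $E\to\infty$. So the first two moments of $\sum'_{q\mid c}1$ over $c\le X$ are both $1+o(1)$, as in the Turán–Kubilius inequality. Hence
$$\sum_{c\le X}\Big|{\sum_{q\mid c}}'1-1\Big|=o(X). \tag{14}$$

The integers $c\le X$ with $P^+(c)\le\sqrt y$ number $(\rho(2u)+o(1))X\ll\rho(u)X/u$. For the other $c$, write $p=P^+(c)$. Up to an admissible error, the sum in Theorem 2 equals
$$\sum_{\sqrt y<p\le y}\ {\sum_q}'\sum_{\substack{b\le X/(pq)\\P^+(b)<p}}g(pqb)\operatorname{sgn}S_{qb}(p)\,\operatorname{sgn}S_p(qb). \tag{15}$$

**Step 2: smoothing the sign at $p$.** Choose an odd polynomial $\Pi$, depending only on $u$, with $|\Pi|\le1$ on $[-2,2]$ and
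$$\int|\Pi(2\cos\theta)-\operatorname{sgn}\cos\theta|\,d\mu_{ST}\le\rho(u)/u.$$
By Lemma 5 with $l=1$, the angles of $S_p(x)$ for $x\in\mathbb F_p^\times$ equidistribute for $\mu_{ST}$ as $p\to\infty$. Also $X/(pq)\ge p$.

Replace $\operatorname{sgn}S_p(qb)$ by $\Pi(S_p(qb))$ in (15). To bound the error, take absolute values and extend the sum to all $b\le X/(pq)$ coprime to $p$. The error is
$$\ll\frac{\rho(u)}u\sum_p{\sum_q}'\frac X{pq}\ll\frac{\rho(u)X}u.$$

**Step 3: inserting the weight.** Now multiply each term by $\Theta\mathcal W(b)$. By (14), the resulting error is at most
$$O(u^{-1/4}\rho(u)X)+{\sum_q}'\sum_b\Delta(b)\,\#\{p:\sqrt y<p\le\min(y,X/(qb))\}.$$
The number of primes counted here is
$$\ll\frac{(X/(qb))^\sigma y^{1-\sigma}}{\log y}\le\frac{u^2(X/(qb))^\sigma}{\log y}.$$
Moreover $\sum'_qq^{-\sigma}\ll1$. By Lemma 8 and (10), the second term of the error is $O(u^{-7}\rho(u)X)$.

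**Step 4: applying Theorem 6.** From now on, implied constants may depend on $u$. The polynomial $\Pi$ is a linear combination of the $U_j$ with $j$ odd. Fix such a $j$, a prime $p\in(\sqrt y,y]$, and a $z$-friable $t\le y$. After expanding $\mathcal W$, we are left with the sums
$$\Sigma(p,t)={\sum_q}'\sum_{\substack{qmn\le X/(pt)\\ \sqrt y<P^+(mn)<p}}g(ptqmn)\,h(tmn)\,w\Big(\log\frac mn\Big)\operatorname{sgn}S_{tqmn}(p)\,F_{p,j}(tqmn).$$
It suffices to show that
$$\Sigma(p,t)\ll\frac X{pt}\Lambda^{-3}, \tag{16}$$
since then $\Theta\sum_{p,t}|\Sigma(p,t)|\ll X/\Lambda$.

Restrict each $r_i$ to a dyadic interval $(R_i,2R_i]$. Restrict $m$ to $(e^{1/10}N,e^{2/10}N]$, where $N$ runs over powers of $e^{1/10}$. The support of $w$ then gives $m,n\in(N,2N]$. Only boxes with $R_1\cdots R_KN^2\le X/(pt)$ occur. Those with $N\le X^{1/3}$ contribute at most $X^{2/3+o(1)}$, which is admissible because $pt\le y^2$.

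In each remaining box we separate the variables as follows.

- Write $w(\log(m/n))$ as a Fourier integral.
- Remove the condition $qmn\le X/(pt)$ by Perron's formula, at the cost of a factor $O(\Lambda)$.
- Write the condition on $P^+(mn)$ as the difference of the conditions $P^+(m),P^+(n)<p$ and $P^+(m),P^+(n)\le\sqrt y$.

Put $J=\lfloor\Lambda^{1/2}\rfloor$. Cut the primes of $\mathcal I\cap(R_i,2R_i]$ into $O(R_i/(J\log R_i))$ blocks of at most $J$ primes. Fix one block for each $i$, and let $D$ be the product of the primes in their union. The number of terms with $(mn,D)>1$ is $O(J^{K+1}N^2\exp(-\Lambda^{1/4}))=O(N^2)$.

In the other nonzero terms, $p,t,q,m,n$ are pairwise coprime. So $g$ and $h$ factor, and (1) gives
$$S_{tqmn}(p)=S_m(pt\cdot qn)\,S_n(pt\cdot qm)\,S_{tq}(pmn).$$
Absorb into $A_m$ and $B_n$ the conditions that $m$ and $n$ be squarefree and coprime to $pt$. Absorb the condition $(q,t)=1$ into $W_q$. The sum then has the form treated in Theorem 6, with bounded $A$, $B$, $W_q$, and with
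$$F(x)=F_{p,j}(tx),\qquad s=tD,\qquad d=J^K,\qquad H=\exp(\Lambda^{9/10}).$$

We check the hypotheses. We have $p\nmid s$, because $s$ is $z$-friable. Also $\log D\le K\Lambda^{5/6}$, $\log p\ge\Lambda/(2u)$ and $sp^{4/5}\le y^2\le N$. So (4) holds, and each choice of blocks contributes $O(J^{K/2}N^2)$.

A box therefore contributes
$$\ll E^{-K}\Lambda J^{-K/2}N^2\prod_i\frac{R_i}{\log R_i}.$$
The sum over $N$ is geometric, and $\sum_{R_i}1/\log R_i\ll E$. The total is $O(\Lambda^{1-K/4}X/(pt))$, which is (16). ∎

## 7. Proofs of Theorem 3 and Corollary 4

*Proof of Theorem 3.* Fix a prime $p\equiv2\pmod3$ that is large in terms of $a$. Fix a product $t$ of $k-3$ distinct primes, each larger than $p+6$. Consider the linear forms
$$v_1=x,\quad v_2=2y+(p+4)x,\quad v_3=y+2x,\quad v_4=y,\quad v_5=2y-px.$$
Put $(q_1,\dots,q_5)=(p,2,p,2,p)$ and $c_i=tq_iv_iv_{i+1}$, with indices taken modulo 5. We have the identities
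$$pv_2-pv_5=p(2p+4)v_1,\qquad pv_1+2v_3=v_2,\qquad 2v_2+pv_4=(p+4)v_3,$$
$$pv_3+2v_5=(p+4)v_4,\qquad 2v_4-pv_1=v_5.$$
They show that
$$q_{i-1}v_{i-1}\equiv\pm q_iv_{i+1}\pmod{v_i}\qquad\text{for every } i. \tag{17}$$

For $x_0\in\mathbb F_p^\times$, impose the conditions
$$x\equiv y\equiv x_0\pmod p,\qquad x\equiv y\equiv1\pmod t,\qquad(x,y)\equiv(1,5)\pmod6.$$
All five forms are then coprime to $6pt$. There is no obstruction at any other prime $\ell$, since five lines through the origin cannot cover $\mathbb F_\ell^2$ when $\ell\ge5$. No two of the forms are proportional.

The theorem of Green, Tao and Ziegler [GTZ] gives the Hardy–Littlewood asymptotic for every such system. It provides $\gg N^2/(\log N)^5$ pairs with $N<x\le2N$ and $2pN<y\le3pN$, in the prescribed classes, for which the $v_i$ are distinct primes. For these pairs, each $c_i$ is squarefree, has exactly $k$ prime factors, and is $O(N^2)$.

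By (1) and (17), the factors at $v_i$ in $S(c_{i-1})$ and $S(c_i)$ are equal. The two factors at $2$ are also equal. The factors at $t$ are constant. None of these factors vanishes, by Lemma 5. So, up to a sign independent of $x_0$, the product $\prod_iS(c_i)$ has the sign of
$$G(x_0)=S_p(6tx_0^2)\,S_p(3tx_0^2)\,S_p(2tx_0^2).$$

We have $|G|\le8$. By Lemma 5 and the identity $U_1^2=1+U_2$, the function $G$ has mean $O(p^{-1/2})$ and mean square $1+O(p^{-1/2})$. So it takes both signs when $p$ is large.

If a product of five nonzero real numbers has a given sign, then at least one of them has that sign. Each modulus arises from $O(1)$ pairs $(x,y)$. Taking $N$ to be a small multiple of $\sqrt X$ finishes the proof. ∎

*Proof of Corollary 4.* Over the primes of a large dyadic interval, the means of $\lambda(p)$, $\lambda(p)^2$ and $\lambda(p)^4$ tend to $0$, $1$ and $2$. The first of these facts is the prime number theorem for the form; for the others see [Xi1, Lemma 3.1]. The bound for $\sum\lambda(c)S(c)$ is therefore (2) with $g_i=\lambda/2$ and all $j_i=1$.

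These moments and Hölder's inequality show that $\lambda(p)$ takes each sign on a positive proportion of those primes. Restrict each $p_i$ to the primes with a prescribed sign of $\lambda$. This selects a positive proportion of $\mathcal C$ on which $\lambda(c)$ has whichever sign we wish. By (2), with the $g_i$ equal to indicator functions, the angles still equidistribute on this subset. So $\eta S(c)$ has the opposite sign on asymptotically half of it.

For the last assertion, let $g$ be completely multiplicative, with $g(p)=1$ if $\lambda(p)>0$ and $g(p)=-1$ otherwise. Then $g(c)\lambda(c)\ge0$ for squarefree $c$. Hall and Tenenbaum [HT] show that every multiplicative function $g_0$ with values in $[-1,1]$ satisfies
$$\sum_{n\le X}g_0(n)\ll X\exp\Big(-0.3\sum_{p\le X}\frac{1-g_0(p)}p\Big).$$
Hence $\sum_{c\in\mathcal S(X,u)}g(c)=o(X)$ for fixed $u$. Now apply Theorem 2 to the functions $1$ and $g$. Each of the four sign patterns of $(g(c),S(c))$ occurs for a proportion $\frac14+O_a(u^{-1/4})$ of $\mathcal S(X,u)$. Fixing $u$ large completes the proof. ∎
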